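\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem*{Thbis}{Theorem}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Alg}{ALGORITHM}
\newtheorem*{Rks}{Remarks}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\site}{\mathrm{site}}
\newcommand{\W}{\mathcal{W}}

\title{\textbf{Quenched universality of critical percolation\\ on random triangulations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider critical site, bond and face percolation on large Boltzmann triangulations with a boundary. We prove that their crossing probabilities, computed conditionally on the map, are asymptotically equal. The same holds along a whole curve of mixed models, and on the uniform infinite half-planar triangulation, where equality was known after averaging over the map. Together with the theorem of Holden and Sun on site percolation, this gives the quenched Cardy formula for all these models. It also gives convergence to Liouville quantum gravity under the Cardy embedding built from face percolation or from any mixed model.
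\end{abstract}

\section{Introduction}

This paper asks whether the large-scale behaviour of critical percolation on a random triangulation depends on which elements of the map are coloured. The maps are the Boltzmann triangulation $M_n$ of the $n$-gon and its local limit, the Uniform Infinite Half-Planar Triangulation (UIHPT). The thresholds of site, bond and face percolation on the UIHPT are $1/2$, $1/4$ and $4/5$ (\cite{A05}, \cite{AC}), and we always work at these values. We also consider \emph{mixed models}, in which a path must visit open triangles and cross open edges. Triangles are open with probability $s$ and edges with probability $b$, where
\begin{equation}\label{curve}
b(5s-1)=3,\qquad 4/5\le s\le 1 .
\end{equation}
This curve joins face percolation ($b=1$) to the dual of bond percolation ($s=1$). Precise definitions are given in Section \ref{S2}.

Cardy's formula \cite{Ca}, proved by Smirnov \cite{Sm} on the triangular lattice, is expected to hold for all critical planar percolation models. On random maps, the following universality result is due to Angel for sites and to Richier for bonds and faces.

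\begin{Thbis}[Theorem 3.3 in \cite{A05}, Theorem 1.2 in \cite{Ri}]
Let $a,a'>0$. For site, bond and face percolation on the UIHPT, the probability that the boundary segments $[-\lambda a,0]$ and $[\lambda a',\infty)$ are connected tends to $\frac1\pi\arccos\frac{a'-a}{a'+a}$ as $\lambda\to\infty$.
\end{Thbis}

This probability is \emph{annealed}, that is, averaged over the map, so the theorem does not say that two models behave alike on a given map. Cardy's formula should describe the \emph{quenched} probability, which is conditional on the map and remains random in the limit. Gwynne and Miller \cite{GM} proved annealed convergence to $\mathrm{SLE}_6$ for site percolation on triangulations and face percolation on quadrangulations. Holden and Sun \cite{HS} then obtained the quenched limit of site percolation on triangulations. Recent preprints give annealed limits for Voronoi percolation \cite{O1} and Fortuin--Kasteleyn maps \cite{O2}, and tightness for other peeling explorations \cite{MR}. None of these works compares two percolation models on the same map.

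\medskip

We make this comparison in Section \ref{S3}. Cut the boundary of $M_n$ into four consecutive arcs $A,B,C,D$. Let $X^*(A,C)$ be the probability, given $M_n$, that $A$ is connected to $C$ in the model $*$. Our main result is the following.

\begin{Th}\label{main}
Let $*$ be bond percolation, face percolation or any mixed model, and let $\kappa>0$. Then
$$\max\big|X^*(A,C)-X^{\site}(A,C)\big|\underset{n\to\infty}{\longrightarrow}0\quad\text{in probability,}$$
where the maximum is over all choices of four arcs having at least $\kappa n$ edges each.
\end{Th}

After rescaling, $M_n$ converges to the Brownian disk. This surface has a conformal structure, that of the $\sqrt{8/3}$-Liouville quantum gravity (LQG) disk. For site percolation the next statement is Theorem 1.4 in \cite{HS}, and Theorem \ref{main} extends it at once to the other models.

\begin{Cor}[Cardy's formula]
Cut the boundary at three uniform points into arcs $A\cup B$, $C$ and $D$, and choose uniformly the point separating $A$ from $B$. Map the limiting disk conformally onto the equilateral triangle with unit sides $A\cup B$, $C$ and $D$. For each of the above models, $X^*(A,C)$ converges in law to the length of the image of $A$.
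\end{Cor}

Section \ref{S4} extends the comparison to the bulk and to the half-plane. Cut the boundary into three arcs $D,A,C$, and let $\Theta^*(v)$ be the quenched probability that a simple crossing from $A$ to $C$ separates the vertex $v$ from $D$. Permuting the arcs cyclically gives three numbers. Normalized to have sum one, they are the barycentric coordinates of $v$ in the \emph{Cardy embedding} of \cite{HS}.

\begin{Th}\label{bulk}
For face percolation and every mixed model, and for any sequence of three arcs having at least $\kappa n$ edges each,
$$n^{-2}\sum_{v\text{ inner}}\big|\Theta^{*}(v)-\Theta^{\site}(v)\big|\underset{n\to\infty}{\longrightarrow}0\quad\text{in probability.}$$
Consequently, for three uniform cut points, the image of the rescaled counting measure on vertices under the Cardy embedding of the model converges in law to the area measure of the $\sqrt{8/3}$-LQG disk.
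\end{Th}

\begin{Th}\label{half}
On the UIHPT, let $X^*_\lambda$ be the quenched probability of a crossing from $[-\lambda a,0]$ to $[\lambda a',\infty)$. For each model of Theorem \ref{main}, $X^*_\lambda-X^{\site}_\lambda\to0$ in probability as $\lambda\to\infty$.
\end{Th}

\begin{Rks}
We follow the site interface by peeling, and record the quenched crossing probability of the \emph{other} model in the unexplored map. Its increments are combinations of discrete gradients whose coefficients have mean zero exactly on the curve \eqref{curve}. There are about $n^{3/2}$ increments of size about $1/n$, so a cancellation is needed. We move the computation to a function $H$ which is almost harmonic for the reversed peeling process. The reversed steps almost commute on $H$, which makes $H$ locally affine in the boundary lengths. Since the steps have infinite variance, an energy bound forces the slope to vanish.

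The explorations come from \cite{A05} and \cite{AC}. The use of squared influences together with an exploration that rarely visits any given point goes back to \cite{BKS} and \cite{SS}, and was applied to quenched crossing probabilities in \cite{AGMT}. The passage from commutation to invariance is modelled on the Choquet--Deny theorem.

We do not prove convergence of the interfaces as curves. Nor do we treat quadrangulations, because Lemma \ref{rare} is deduced from \cite{HS}. That lemma is the only use of a scaling limit of maps in the proof of Theorem \ref{main}.
\end{Rks}

\section{Random triangulations and percolation models}\label{S2}

We write $\lesssim$ for an inequality up to a constant that does not depend on $n$.

\subsection{Definitions and distributions on triangulations}

A triangulation of the $p$-gon is a loopless planar map, rooted on a simple outer face of degree $p$, whose other faces are triangles. Multiple edges are allowed, and a single edge counts as a triangulation of the $2$-gon. Let $|M|$ be the number of inner vertices of $M$, let $w(M)=(2/27)^{|M|}$, and let $Z_p$ be the total weight of the triangulations of the $p$-gon. The Boltzmann law is $w/Z_p$. Put $W_p=9^{-p}Z_p$ and $q_k=9^{-k}Z_{k+1}$. Then, for some constant $c_0>0$,
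\begin{equation}\label{enum}
W_p\sim c_0\,p^{-5/2},\qquad \sum_{k\ge1}q_k=\frac16,\qquad\sum_{k\ge1}kq_k=\frac13 .
\end{equation}
Under the Boltzmann law, $|M|/p^2$ is uniformly integrable and its mean tends to $2/3$. For these facts see Sections 2 and 3 of \cite{CLG}.

\subsection{Percolation models}

An \emph{arc} is a set of consecutive boundary edges, read counterclockwise. A boundary vertex \emph{belongs} to the arc containing the edge just before it. Crossings from $A$ to $C$ are defined as follows.

\begin{itemize}
\item \emph{Site.} Inner vertices are black or white with probability $1/2$. A crossing is a path from a vertex belonging to $A$ to one belonging to $C$, whose other vertices are inner and black.
\item \emph{Bond.} Edges are open with probability $1/4$. A crossing is an open path from an endpoint of an edge of $A$ to an endpoint of an edge of $C$.
\item \emph{Mixed.} A crossing is a sequence $e_0,f_1,e_1,\dots,f_k,e_k$ of open edges and open triangles, each incident to the next, with $e_0\in A$ and $e_k\in C$.
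\end{itemize}
Planar duality gives $X^{\mathrm{bond}}(B,D)=1-X^{1,3/4}(A,C)$ and $X^{\site}(B,D)=1-X^{\site}(A,C)$. It is therefore enough to prove Theorem \ref{main} for mixed models.

When $B$ is empty, we call \emph{corner} the common point of $A$ and $C$. Then $\Theta^*(v)$ is the quenched probability that some simple crossing has $v$ on the side of the corner. In the site model, $v$ may also lie on the crossing.

\subsection{Spatial Markov property and peeling process}

Fix the lengths of $B$ and $C$, with sum $m\ge\kappa n$. A \emph{state} is a triple $\sigma=(M,l,r)$, where $l,r\ge1$ and $M$ is a triangulation of the $(l+r+m)$-gon. Read from the root, its boundary consists of $B$, $C$, an arc $D$ of $l$ edges and an arc $A$ of $r$ edges. The first edge of $A$ is the \emph{tip}. We write $z(\sigma)=(l,r)$ and
$$\nu(\sigma)=9^{-(l+r+m)}\,w(M)/W_n .$$
The states with given $z$ have total mass $W_{l+r+m}/W_n\lesssim1$. When $l+r+m=n$, they carry the Boltzmann law. Norms and scalar products are those of $L^2(\nu)$.

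\begin{Alg}\label{alg1}
(Site percolation) Colour black the vertices belonging to $A$ or $C$, and white those belonging to $B$ or $D$. Reveal the triangle incident to the tip, and look at its third vertex.
\begin{itemize}
\item If it is inner, reveal its colour and remove the triangle. Then $z$ increases by $(0,1)$ if the vertex is black, and by $(1,0)$ if it is white.
\item If it belongs to $D$ or $A$ and lies $k$ edges away from the tip, remove the triangle and the $(k+1)$-gon that it cuts off. Then $z$ decreases by $(k,0)$ or $(0,k)$ respectively.
\item If it belongs to $B$ or $C$, stop.
\end{itemize}
In the first two cases, repeat with the new state.
\end{Alg}

The site crossing occurs exactly when the algorithm stops on $C$.

A \emph{step} $\xi$ is either $\bullet$, or $\circ$, or a \emph{jump}. A jump consists of a side and of the triangulation $U$ of the $(k+1)$-gon that is cut off. Put $\mu(\bullet)=\mu(\circ)=1/3$, and give a jump the weight $\mu(\xi)=9^{-k}w(U)$. Let $\Delta(\xi)$ be the increment of $z$. By \eqref{enum}, $\mu$ is a probability measure and $\Delta$ is centred. Each coordinate of $\Delta$ is in the domain of attraction of a spectrally negative $3/2$-stable law.

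Steps can be undone. If $z(\sigma)-\Delta(\xi)$ has positive coordinates, gluing back the removed part gives the unique state $\xi\sigma$ from which the step $\xi$ leads to $\sigma$. Comparing weights, we find
\begin{equation}\label{bal}
\nu(\xi\sigma)\,\P(\text{the step made from }\xi\sigma\text{ is }\xi)=\mu(\xi)\,\nu(\sigma).
\end{equation}
The probability on the left is $1/2$ for $\bullet$ and $\circ$, and $1$ for a jump.

For a word $\gamma=\xi_1\cdots\xi_t$ we set $\gamma\sigma=\xi_1(\cdots(\xi_t\sigma))$, $\mu(\gamma)=\prod\mu(\xi_i)$ and $\Delta(\gamma)=\sum\Delta(\xi_i)$. Starting from $M_n$, the probability of making the steps $\gamma$ and arriving at a compatible state $\sigma$ is $\mu(\gamma)\nu(\sigma)$. Hence the current map is Boltzmann given the steps. Moreover, until the algorithm stops, the steps have a bounded density with respect to i.i.d.\ steps of law $\mu$.

When the algorithm stops, the last triangle separates two independent Boltzmann polygons, of perimeters $p_1>l$ and $p_2>r$. For given $z$, the states in which it stops at a given vertex have mass
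\begin{equation}\label{stop}
9\,W_{p_1}W_{p_2}/W_n\lesssim n^{-5/2}\qquad\text{if }l,r\gtrsim n .
\end{equation}

\subsection{Scaling limit of site percolation}

Let $d$ be the graph distance on $M_n$ divided by $\sqrt n$. Under a monochromatic boundary condition, every cluster not containing the boundary is surrounded by an interface loop.

\begin{Thbis}[Theorem 1.6 in \cite{HS}]
Take $k$ site percolations on $M_n$, independent given $M_n$, with monochromatic boundary condition. The rescaled map with its boundary curve, decorated by each of the $k$ loop ensembles, converges jointly in law to a Brownian disk decorated by $k$ independent $\mathrm{CLE}_6$, in the Gromov--Hausdorff--Prokhorov--uniform--loop topology.
\end{Thbis}

In this topology the boundary curve converges uniformly, here to a simple closed curve, and each macroscopic loop is uniformly close to a limiting loop. The $k$ limiting copies of the disk are identified in a unique way. Indeed, the isometries fixing the boundary form a compact group of homeomorphisms of the disk, which is trivial by Ker\'ekj\'art\'o's theorem \cite{Ko}.

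\begin{Lem}\label{rare}
\emph{(a)} Let $\omega_n(\delta)$ be the maximum of $X^{\site}(I,J)$ over arcs with $|I|\le\delta n$ that are separated by at least $\kappa n$ edges on either side. Then $\lim_{\delta\to0}\limsup_n\E\,\omega_n(\delta)=0$.

\emph{(b)} Start Algorithm \ref{alg1} on $M_n$ with a tip chosen uniformly among at least $\delta n$ positions. For every fixed $R$,
$$\E\Big[\max_x\P(\text{a triangle within graph distance $R$ of $x$ is revealed}\mid M_n)\Big]\longrightarrow0 .$$
\end{Lem}

\begin{proof}
Let $\lambda_n(\rho,\eta)$ be the maximum over $x$ of the quenched probability that a loop of $d$-diameter at least $\eta$ passes within distance $\rho$ of $x$. By symmetry it does not depend on the colour of the boundary. We claim that
\begin{equation}\label{lam}
\lim_{\rho\to0}\limsup_n\E\,\lambda_n(\rho,\eta)=0 .
\end{equation}
The moment $\E\lambda_n^k$ is at most the probability that some $x$ is close to such a loop in each of $k$ independent configurations. Let $n\to\infty$ and then $\rho\to0$. The limit is at most the probability that some point of the closed disk lies on a loop of each of $k$ independent $\mathrm{CLE}_6$. By Russo--Seymour--Welsh estimates and \cite{CN}, a $\mathrm{CLE}_6$ loop of Euclidean diameter at least $\eta'$ meets a given ball of radius $\rho$ with probability $O(\rho^c)$, for some $c>0$. For $k>2/c$ a covering argument shows that there is no common point. This proves \eqref{lam}.

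(a) For small $\eta$, and then small $\delta$, with high probability all the pairs considered satisfy $d(I,J)\ge2\eta$ and $\operatorname{diam}I\le\rho/2$. A crossing gives a black cluster of inner vertices adjacent to both $I$ and $J$. With a white boundary, the loop around this cluster visits both arcs. So $\omega_n(\delta)\le\lambda_n(\rho,\eta)$ on this event.

(b) Let $A_0,D_0$ be the initial arcs. At any time, the black endpoint of the tip is joined to $A_0$ by a black path, and the white endpoint is joined to $D_0$ by a white path. Suppose the tip is at distance at least $\eta$ from $A_0$. With a white boundary, the loop around the cluster of its black endpoint crosses the tip and visits $A_0$. The same holds for $D_0$ with the colours exchanged. By \eqref{lam}, it remains to bound the quenched probability that $x$ is within distance $2\eta$ of both $A_0$ and $D_0$.

The limiting boundary is simple. So for any $\delta'<\kappa$, if $\eta$ is small, then with high probability the boundary points within distance $2\eta$ of any given $x$ lie in an arc of at most $\delta'n$ edges. If this arc meets $A_0$ and $D_0$, it contains the initial tip. This has probability at most $\delta'/\delta$.
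\end{proof}

\section{Universality of quenched crossing probabilities}\label{S3}

Fix a mixed model and $\kappa,\delta>0$. For each $n$, fix lengths $|B|,|C|\ge\kappa n$ and a set $\W$ of at least $\delta n$ integers $r$ satisfying $r\ge\kappa n$ and $n-m-r\ge\kappa n$. The \emph{starting states} are the $(M,n-m-r,r)$ with $r\in\W$. We run Algorithm \ref{alg1} from $M_n$ with $r$ uniform in $\W$. We denote its states by $\sigma_0,\dots,\sigma_\tau$ and its steps by $\xi_1,\dots,\xi_\tau$.

Let $\varphi(\sigma)$ and $\varphi^0(\sigma)$ be the probabilities of a crossing from $A$ to $C$ in the state $\sigma$, for the mixed model and the site model respectively. Set
$$g(M)=\frac1{|\W|}\sum_{r\in\W}(\varphi-\varphi^0)(M,n-m-r,r).$$
We also view $g$ as a function of the starting state. Most of this section is devoted to the following statement.

\begin{Prop}\label{avg}
We have $\E[g(M_n)^2]\to0$.
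\end{Prop}

\subsection{Crossing probabilities along the peeling process}

The mixed model has its own exploration.

\begin{Alg}\label{alg2}
(Mixed model) Reveal whether the tip is open. If it is closed, move it from $A$ to $D$. If it is open, reveal the incident triangle and whether it is open, and stop if its third vertex belongs to $B$ or $C$. Otherwise remove the triangle and the polygon it cuts off, if any. Add the one or two newly exposed sides to $A$ if the triangle is open, and to $D$ if it is closed. Then repeat.
\end{Alg}

This preserves the crossing event, because the polygon that is cut off communicates with the rest of the map only through the triangle. The analogue of \eqref{bal} holds, with a step law whose increment $\tilde\Delta$ has coordinates at most $2$ and tails of order $k^{-3/2}$. The sum of the two coordinates is centred by \eqref{enum}. The second coordinate has mean
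$$-(1-b)+b\big(\tfrac53s-1-\tfrac13\big),$$
which vanishes by \eqref{curve}. So $\tilde\Delta$ is centred.

Define $\nabla\varphi(M,l,r)=\varphi(M,l,r)-\varphi(M,l+1,r-1)\in[0,1]$, with $\varphi=0$ when $A$ is empty. Let $\varphi^+$ be the crossing probability given that the tip is open, and let $\alpha=(1-b)/b$. The identity $\varphi=(1-b)(\varphi-\nabla\varphi)+b\varphi^+$ gives
\begin{equation}\label{plus}
\varphi^+=\varphi+\alpha\nabla\varphi .
\end{equation}
Finally put $c(\bullet)=1-2s$, $c(\circ)=2-2s$, and $c(\xi)=1-s$ for every jump $\xi$. Note that $|c|\le1$.

\begin{Lem}\label{ident}
Suppose that Algorithm \ref{alg1} does not stop at $\sigma$, but makes a step $\xi$ to a state $\sigma'$. Averaging over the revealed colour, if there is one,
$$\E[\varphi(\sigma')]-\varphi(\sigma)=\alpha\nabla\varphi(\sigma)+\E[c(\xi)\nabla\varphi(\sigma')] .$$
Moreover, $\alpha+\sum_\xi\mu(\xi)c(\xi)=0$.
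\end{Lem}

\begin{proof}
For a jump, Algorithm \ref{alg2} gives $\varphi^+(\sigma)=\varphi(\sigma')-(1-s)\nabla\varphi(\sigma')$. If the third vertex is inner, let $\sigma^\bullet$ and $\sigma^\circ$ be the two possible values of $\sigma'$. Then
$$\varphi^+(\sigma)=\varphi(\sigma^\bullet)-(1-s)\big(\nabla\varphi(\sigma^\bullet)+\nabla\varphi(\sigma^\circ)\big),\qquad\varphi(\sigma^\circ)=\varphi(\sigma^\bullet)-\nabla\varphi(\sigma^\bullet).$$
In both cases the first claim follows from \eqref{plus}. For the second, $\sum\mu(\xi)c(\xi)=(4-5s)/3$, while \eqref{curve} gives $\alpha=(5s-4)/3$.
\end{proof}

Fix $\varepsilon\in(0,\kappa/2)$; implicit constants may depend on it. Let
$$u(l,r)=\min\Big(\frac ln,\frac rn,\frac n{l+r}\Big),\qquad\Omega=\{z:u(z)\ge\varepsilon\}.$$
We also write $\Omega$ for the set of states with $z(\sigma)\in\Omega$.

\begin{Lem}\label{energy}
We have $\|\1_\Omega\nabla\varphi\|^2\lesssim n^{1/2}$.
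\end{Lem}

\begin{proof}
Let $\psi(z)=\Psi(z/n)$, where $\Psi$ is smooth, $[0,1]$-valued, compactly supported in $(0,\infty)^2$, and equal to $1$ on a neighbourhood of $\Omega/n$. Make one step of Algorithm \ref{alg2} from $\sigma$. Let $V(\sigma)$ be the variance of the conditional crossing probability after this step. This conditional probability has mean $\varphi(\sigma)$, and it equals $\varphi$ of the new state unless the algorithm stops. By the analogue of \eqref{bal},
$$\sum_\sigma\nu(\sigma)\psi(z)V(\sigma)\le\sum_\sigma\nu(\sigma)\varphi(\sigma)^2\big(\E\psi(z-\tilde\Delta)-\psi(z)\big)+\sum_\sigma\nu(\sigma)\psi(z)\1_{\{\text{third vertex in }B\cup C\}},$$
where $z=z(\sigma)$. Since $\tilde\Delta$ is centred, Taylor's formula gives
$$|\E\psi(z-\tilde\Delta)-\psi(z)|\lesssim\E\min\big(|\tilde\Delta|^2/n^2,|\tilde\Delta|/n\big)\lesssim n^{-3/2}.$$
Only $O(n^2)$ values of $z$ contribute, each with bounded mass. So the first sum on the right is $O(n^{1/2})$. The second is also $O(n^{1/2})$, by \eqref{stop}.

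If $b<1$, the outcome where the tip is closed shows that $V(\sigma)\ge(1-b)\nabla\varphi(\sigma)^2$, and we are done. If $b=1$, then $s=4/5$. For any $\sigma'\in\Omega$, the two outcomes for the triangle on the tip of $\bullet\sigma'$ give $V(\bullet\sigma')\ge s(1-s)\nabla\varphi(\sigma')^2$. We conclude using $\nu(\bullet\sigma')=\frac23\nu(\sigma')$.
\end{proof}

The next lemma will be used when the exploration stops.

\begin{Lem}\label{single}
In a Boltzmann triangulation, the following hold as $N\to\infty$, uniformly in the lengths of the arcs.

\emph{(a)} If $|A|=1$ and $|B|,|D|\ge N$, then $\E X^{s,b}(A,C)\to0$.

\emph{(b)} If $|D|=1$ and $|A|,|C|\ge N$, then $\E X^{s,b}(A,C)\to1$.
\end{Lem}

\begin{proof}
In case (a), let Algorithm \ref{alg2} continue when the third vertex belongs to $B$, by discarding the polygon on the side of $A$. This preserves the crossing event. In case (b), let it continue when the third vertex belongs to $C$, by discarding the polygon on the side of $D$. This can only destroy crossings. Since $W_{p+j}/W_p\to1$, the probability of any given finite sequence of steps converges to its value for i.i.d.\ steps. So it is enough to show that, for i.i.d.\ steps, the question is almost surely settled in finite time.

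The length $|A|$ in case (a), or $|D|$ in case (b), follows a centred walk, except that it is reset to $0$ or $1$ when the arc is swallowed. It therefore keeps returning to $\{0,1\}$. In case (a), each return gives a fixed positive chance that $A$ is empty after the next step. In case (b), each return gives a fixed positive chance that the tip and its triangle are open, and that this triangle cuts off the last edge of $C$ and is joined to it by an open path.
\end{proof}

\subsection{The reversed peeling process}

We stop the exploration gradually near the boundary of $\Omega$. Let $\theta$ be equal to $0$ on $[0,\varepsilon]$, equal to $1$ on $[2\varepsilon,\infty)$, and affine in between. For $t\le\tau$, set
$$\chi_t=\min_{i\le t}\theta\big(u(z(\sigma_i))\big).$$
Then $\chi_0=1$ and $0\le\chi_{t-1}-\chi_t\lesssim|\Delta(\xi_t)|/n$. Let $\mathsf B$ be the event that $\chi_\tau<1$. We have
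\begin{equation}\label{bad}
\lim_{\varepsilon\to0}\limsup_n\P(\mathsf B)=0 .
\end{equation}
Indeed, by the density bound we may use i.i.d.\ steps, killed when the walk leaves the quadrant. Each coordinate then rescales to a spectrally negative $3/2$-stable process. Such a process enters the negative half-line in finite time, by a jump, and stays bounded away from $0$ until then (Chapter VIII of \cite{Be}).

Let $G(z)$ be $|\W|^{-1}$ times the total $\mu$-weight of the words $\gamma$ such that $z-\Delta(\gamma)$ is the position of a starting state. By the local limit theorem, the sum of $t$ increments takes any given value with probability $O(t^{-4/3})$. Its two coordinates add up to any given value with probability $O(t^{-2/3})$. Hence
\begin{equation}\label{green}
\sup_zG(z)\lesssim\frac1n\Big(1+\sum_{1\le t\le n^{3/2}}t^{-2/3}\Big)+\sum_{t>n^{3/2}}t^{-4/3}\lesssim n^{-1/2}.
\end{equation}

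From now on, $\sum_{\gamma:\sigma}$ denotes $|\W|^{-1}$ times the sum over the words $\gamma$ for which $\gamma\sigma$ is a starting state. For such a word, $\chi(\gamma,\sigma)$ is the value of $\chi_t$ at the end of the corresponding history. It depends only on $\gamma$ and $z(\sigma)$. The central object of the proof is
$$H(\sigma)=\sum_{\gamma:\sigma}\mu(\gamma)\,\chi(\gamma,\sigma)\,g(\gamma\sigma).$$
It vanishes outside $\Omega$, and $|H|\le G$. By \eqref{bal}, for every bounded function $F$,
\begin{equation}\label{dual}
\E\Big[g\sum_{t\le\tau}\chi_tF(\sigma_t)\Big]=\langle H,F\rangle .
\end{equation}

For a word $\pi$, let $T_\pi F(\sigma)=F(\pi\sigma)$, with value $0$ if $\pi\sigma$ is undefined. Let $P=\sum_\xi\mu(\xi)T_\xi$. By \eqref{bal}, we have $\sum_\xi\mu(\xi)\|T_\xi F\|^2\le\|F\|^2$. Thus each $T_\pi$ is bounded uniformly in $n$, and
\begin{equation}\label{dir}
\mathcal E(F):=\sum_\xi\mu(\xi)\|T_\xi F-F\|^2\le2\langle F-PF,F\rangle .
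\end{equation}

\begin{Lem}\label{harm}
We have $\|H-PH\|^2\lesssim n^{-1}$ and $\mathcal E(H)\lesssim n^{-1/2}$.
\end{Lem}

\begin{proof}
The function $PH$ is given by the same sum as $H$, restricted to nonempty words, with $\chi_{t-1}$ in place of $\chi_t$. So $H-PH$ is the sum of two terms.

The first comes from the empty word. It is bounded by $1/|\W|$, and its $L^1(\nu)$ norm is at most $1$. The second is the sum over nonempty words with weight $\chi_t-\chi_{t-1}$. It is bounded by a constant times $n^{-1}\sum_\xi\mu(\xi)|\Delta(\xi)|\sup G\lesssim n^{-3/2}$. Its $L^1(\nu)$ norm is at most $\E\sum_t(\chi_{t-1}-\chi_t)\le1$.

This proves the first bound. For the second, \eqref{dir} gives $\mathcal E(H)\le4\sup G$.
\end{proof}

Lemmas \ref{energy} and \ref{harm} show that pairing $\nabla\varphi$ with an increment of $H$ gives a quantity of order at most one. We need to gain a factor tending to zero.

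\subsection{Local modifications of the map}

Let $U$ be a set of vertices and edges. To \emph{block} $U$ in the site model is to delete its vertices. To block $U$ in the mixed model is to close its edges if $b<1$, and to close the triangles incident to its edges if $b=1$.

\begin{Lem}\label{infl}
There are weights $I_x=I_x(M)\ge0$, indexed by the vertices and edges of $M$, such that $\sum_xI_x^2\lesssim1$ and the following holds. Blocking a set $U$ of bounded size, containing no vertex of $B\cup C$, changes $g(M)$ by at most a constant times $\sum_{x\in U}I_x$.
\end{Lem}

\begin{proof}
By averaging, it is enough to treat a single crossing probability. The crossing event is increasing in independent bits. The influence of a bit is the probability that it is pivotal, and this is a constant multiple of its covariance with the event. So Bessel's inequality bounds the sum of the squared influences.

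Conditioning on boundedly many bits multiplies probabilities by at most a constant. Closing these bits one at a time therefore costs at most a constant times the sum of their influences. This settles the mixed model. We take for $I_x$ the influence of the edge $x$ if $b<1$, and the sum of the influences of the triangles incident to it if $b=1$.

In the site model, we use the influences for inner vertices. For $x$ belonging to $A$, let $I_x$ be the probability that $x$ is the first vertex of $A$ from which a crossing starts. These numbers sum to at most one. If deleting some vertices of $A$ destroys all crossings, then that first vertex is among them. The same conditioning argument concludes.
\end{proof}

\begin{Prop}\label{comm}
Let $\pi,\pi'$ be fixed words, possibly empty, with $\Delta(\pi)=\Delta(\pi')$. Then $n^{1/4}\|T_\pi H-T_{\pi'}H\|\to0$.
\end{Prop}

\begin{proof}
\emph{Step 1: comparing two maps.} Choose $R$ larger than $2$ plus the sum of $|\Delta(\xi)|$ over the letters of both words. We may assume that $z(\sigma)-\Delta(\pi)\in\Omega$, since otherwise both functions vanish at $\sigma$. The states $\pi\sigma$ and $\pi'\sigma$ have the same lengths, so
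$$H(\pi\sigma)-H(\pi'\sigma)=\sum_{\gamma:\pi\sigma}\mu(\gamma)\,\chi(\gamma,\pi\sigma)\,\big(g(\gamma\pi\sigma)-g(\gamma\pi'\sigma)\big).$$

Let $\Gamma$ be the path formed by the last $R$ edges of $D$ and the first $R$ edges of $A$ in $\sigma$. Undoing $\pi$ glues a finite region along part of $\Gamma$, and replaces $\Gamma$ by a path with the same endpoints. Undoing $\pi'$ does the same. The two new paths have the same length and the same position of the tip. Hence $\gamma\pi\sigma$ and $\gamma\pi'\sigma$ differ only between $\Gamma$ and the new path. Once both paths are blocked, the two maps have the same crossings.

Say that a vertex or an edge of $D\cup A$ is \emph{near the tip} if it is within $2R$ of the tip along the boundary. Let $\Lambda(\gamma,\sigma)$ be the sum of $I_x(\gamma\sigma)$ over the $x$ near the tip of $\sigma$. By Lemma \ref{infl},
$$|g(\gamma\pi\sigma)-g(\gamma\pi'\sigma)|\lesssim\Lambda(\gamma,\pi\sigma)+\Lambda(\gamma\pi,\sigma)+\Lambda(\gamma,\pi'\sigma)+\Lambda(\gamma\pi',\sigma).$$
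Put $L(\sigma)=\sum_{\gamma:\sigma}\mu(\gamma)\Lambda(\gamma,\sigma)$. Since $\mu(\gamma\pi)=\mu(\gamma)\mu(\pi)$, we obtain
$$|T_\pi H-T_{\pi'}H|\lesssim T_\pi L+T_{\pi'}L+L .$$
It remains to prove that $\|L\|^2=o(n^{-1/2})$.

\emph{Step 2: repeated visits.} Let $\gamma$ be a word of length $t$. Let $K(\gamma)\ge1$ be the number of times $i\le t$ such that one of the two coordinates $y$ of the associated walk satisfies
$$y_i\le y_t+4R\qquad\text{and}\qquad\min_{i\le j\le t}y_j\ge y_t-4R .$$
If some $x$ is near the tip at times $i\le t$, then $i$ is counted. Indeed, as long as $x$ remains on the boundary, it stays in the same arc, at a constant distance from the far end of that arc.

Read $\gamma$ backwards. Each reversed step decreases a given coordinate by one with probability $1/3$. So after each counted time there is a fixed positive chance that this coordinate falls below $y_t-4R$ within $8R+1$ steps, after which it contributes nothing more. The number of counted times therefore has an exponential tail. The Markov property at the $j$-th of them gives, for some $c_1>0$,
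$$\sum_{\gamma:\sigma}\mu(\gamma)\1_{\{K(\gamma)\ge j\}}\lesssim e^{-c_1j}\sup G,\qquad\text{so that}\qquad\sum_{\gamma:\sigma}\mu(\gamma)K(\gamma)^2\lesssim n^{-1/2}.$$

\emph{Step 3: conclusion.} Let $\Lambda_t$ and $K_t$ be the values of $\Lambda$ and $K$ along the exploration. The Cauchy--Schwarz inequality and \eqref{bal} give
$$\|L\|^2\lesssim n^{-1/2}\,\E\sum_{t\le\tau}\frac{\Lambda_t^2}{K_t^2}.$$
Each $\Lambda_t$ has boundedly many terms. At the $j$-th time that $x$ is near the tip, we have $K_t\ge j$. So the last expectation is at most a constant times
$$\E\sum_xI_x^2\;\P(x\text{ is near the tip at some time}\mid M_n).$$
This tends to $0$ by Lemmas \ref{infl} and \ref{rare}(b).
\end{proof}

\subsection{The increments of $H$ are negligible}

\begin{Prop}\label{flat}
We have $n^{1/4}\sum_\xi\mu(\xi)\|T_\xi H-H\|\to0$.
\end{Prop}

\begin{proof}
Put $h=n^{1/4}H$, and write $F\approx F'$ when $\|F-F'\|\to0$. By Lemma \ref{harm} and Proposition \ref{comm},
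$$\mathcal E(h)\lesssim1,\qquad Ph\approx h,\qquad T_\pi h\approx T_{\pi'}h\ \text{ whenever }\Delta(\pi)=\Delta(\pi').$$
We use twice the following fact. If $\sum_\xi\mu(\xi)\|F_\xi\|^2\lesssim1$ and $F_\xi\approx0$ for each $\xi$, then $\sum_\xi\mu(\xi)\|F_\xi\|\to0$. To see it, apply the Cauchy--Schwarz inequality outside a finite set of steps.

Let $f=T_\bullet h-h$, which is bounded in norm. The commutators
$$F_\xi=(T_\xi T_\bullet-T_\bullet T_\xi)h=(T_\xi-1)f-(T_\bullet-1)(T_\xi-1)h$$
satisfy both assumptions of the fact. Therefore
$$Pf-f=\sum_\xi\mu(\xi)F_\xi+(T_\bullet-1)(Ph-h)\approx0 .$$
By \eqref{dir}, $\mathcal E(f)\to0$. Thus $T_\xi f\approx f$ for every step $\xi$, and $T_\bullet^kh\approx h+kf$ for every $k$.

Now let $\xi$ be a jump with $\Delta(\xi)=(0,-k)$. The word $\bullet^k\xi$ has increment zero, so
$$h\approx T_\xi T_\bullet^kh\approx T_\xi h+kf .$$
Summing over any finite set of such jumps, we get
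$$\limsup_n\|f\|^2\sum_\xi\mu(\xi)|\Delta(\xi)|^2\le\limsup_n\mathcal E(h)<\infty .$$
Since $\sum_kk^2q_k=\infty$, this forces $f\approx0$. Hence $T_\xi h\approx h$ for $\xi=\bullet$ and for all jumps on the side of $A$. The same argument applies to $\circ$ and to jumps on the side of $D$. A second use of the fact ends the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Proposition \ref{avg}]
Let $Y$ be the indicator that Algorithm \ref{alg1} stops on $C$. Put $\varphi_t=\varphi(\sigma_t)$ for $t\le\tau$, and $\varphi_{\tau+1}=Y$. Define
$$S=\sum_{t\le\tau}\chi_t(\varphi_{t+1}-\varphi_t).$$
Since $\chi$ is non-increasing, $S$ is an average of telescoping sums, so $|S|\le1$. Outside $\mathsf B$ we have $S=Y-\varphi_0$. As $g=\E[\varphi_0-Y\mid M_n]$, it follows that
$$\E[g^2]\le|\E[gS]|+2\P(\mathsf B).$$
By Lemma \ref{ident} and \eqref{plus},
\begin{multline*}
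\E[gS]=\alpha\,\E\Big[g\sum_{t\le\tau}\chi_t\nabla\varphi(\sigma_t)\Big]+\E\Big[g\sum_{t<\tau}\chi_t\,c(\xi_{t+1})\nabla\varphi(\sigma_{t+1})\Big]\\
+\E\big[g\,\chi_\tau\,(Y-\varphi^+(\sigma_\tau))\big].
\end{multline*}

\emph{The last term.} By \eqref{stop} and \eqref{green}, the algorithm stops at a given vertex with $\chi_\tau>0$ with probability at most a constant times $n^2\cdot n^{-1/2}\cdot n^{-5/2}=1/n$. So for fixed $N$ we may assume that the third vertex is more than $N$ edges away from the common point of $B$ and $C$. Condition on this vertex and on the steps. The two polygons separated by the last triangle are then Boltzmann.

If the vertex belongs to $B$, every crossing enters the polygon containing $C$ through a single edge. By Lemma \ref{single}(a), $\varphi^+$ has small mean. If the vertex belongs to $C$, then in the other polygon, which contains $B$, a single edge separates the remaining parts of $A$ and $C$. By Lemma \ref{single}(b), $\varphi^+$ has mean close to $1$. Letting $n$ and then $N$ tend to infinity, we see that the last term tends to $0$.

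\emph{The first two terms.} In the second term, at most one time with $\sigma_{t+1}\notin\Omega$ contributes, and only on $\mathsf B$. So we may restrict to $\sigma_{t+1}\in\Omega$, with an error of at most $\P(\mathsf B)$. By \eqref{dual} and \eqref{bal}, the two terms then add up to
$$\Big\langle\1_\Omega\nabla\varphi,\ \alpha H+\sum_\xi\mu(\xi)c(\xi)T_\xi H\Big\rangle=\Big\langle\1_\Omega\nabla\varphi,\ \sum_\xi\mu(\xi)c(\xi)(T_\xi H-H)\Big\rangle .$$
The equality is the second part of Lemma \ref{ident}. The right-hand side tends to $0$ by Lemma \ref{energy} and Proposition \ref{flat}.

We have shown that $\limsup_n\E[g^2]\le3\limsup_n\P(\mathsf B)$. Let $\varepsilon\to0$ and use \eqref{bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First take a deterministic sequence of four arcs, and let $r=|A|$. Apply Proposition \ref{avg}, with $\kappa/2$ in place of $\kappa$, to the windows $[r-\delta n,r]$ and $[r,r+\delta n]$. Call the resulting averages $g_-$ and $g_+$. Crossing probabilities increase with $A$, and adding an arc $I$ to $A$ increases $X^{\site}(A,C)$ by at most $X^{\site}(I,C)$. Therefore
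$$|X^{s,b}(A,C)-X^{\site}(A,C)|\le|g_-|+|g_+|+\omega_n(\delta).$$
By Lemma \ref{rare}(a), the left-hand side tends to $0$ in probability.

The convergence thus holds simultaneously for the boundedly many choices of arcs whose endpoints lie on a grid of mesh $\delta n$. Any other pair $(A,C)$ lies between a smaller and a larger pair of grid arcs, whose site crossing probabilities differ by at most $4\omega_n(\delta)$. Monotonicity and Lemma \ref{rare}(a) give the uniform statement.
\end{proof}

\section{The Cardy embedding and the half-plane}\label{S4}

\subsection{Proof of Theorem \ref{bulk}}

We repeat Section \ref{S3} with $B$ empty and with a marked vertex. A state is now a pair $(\sigma,v)$, where $v$ is an inner vertex, and it has mass $n^{-2}\nu(\sigma)$. The starting measure has bounded total mass, and we keep the notation $\P$ and $\E$ for it. The functions $\varphi$ and $\varphi^0$ are $\Theta^{s,b}(v)$ and $\Theta^{\site}(v)$, so $g$ depends on $(M,v)$. Both algorithms now also stop when $v$ is the third vertex or lies in the polygon that is cut off. Let $Y$ be the indicator that Algorithm \ref{alg1} stops on $C$ with $v$ inside the polygon on the side of $A$. The following points have to be checked.

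\medskip
\textbf{Masses.} Relation \eqref{bal} is unchanged. For marked $p$-gons, $W_p$ is replaced by a quantity of order $p^{-1/2}$. So the states with given $z$ still have bounded mass, and \eqref{bad} holds. Suppose $z/n$ lies in a compact subset of $(0,\infty)^2$. Up to constants, the mass of the states where the algorithm stops is at most
\begin{itemize}
\item $n^{-5/2}$ for a stop at a given vertex of $C$;
\item $n^{-2}k^{-1/2}$ for a stop by a jump of size $k$;
\item $n^{-2}$ for a stop at $v$.
\end{itemize}
The total is $O(n^{-3/2})$, as required in Lemma \ref{energy}. Since $\sum_{z\in\Omega}G(z)\lesssim n^{3/2}$, outside $\mathsf B$ we may neglect the stops at $v$. We may also neglect those within a fixed distance $N$ of an endpoint of $C$.

\medskip
\textbf{The explorations.} Run the unmarked Algorithm \ref{alg1} to its end. The simple black crossing closest to $D$ follows the boundary of the polygon on the side of $A$. So $Y$ is the indicator of the event defining $\Theta^{\site}(v)$, unless the algorithm stops at $v$.

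Algorithm \ref{alg2} preserves the event defining $\Theta^{s,b}(v)$ as long as it does not stop. Indeed, a simple crossing through the triangle incident to an open tip may be restarted at the tip, and this can only enlarge the side of the corner. Hence Lemmas \ref{ident} and \ref{energy} hold.

\medskip
\textbf{The function $H$.} Lemma \ref{harm} only uses \eqref{bal} and the bounded total mass of the starting measure. Both events are increasing, so Lemma \ref{infl} holds, with weights depending on $(M,v)$. In the proof of Proposition \ref{comm}, the last expectation acquires a factor $n^{-2}|M_n|$, which is uniformly integrable. The proof of Proposition \ref{flat} is unchanged.

\medskip
\textbf{The last step.} We must show that $\varphi^+(\sigma_\tau)$ is close to $Y$ in mean. The proof of Lemma \ref{single} applies to marked polygons, because the ratios of their weights also tend to $1$. It shows that, with high probability, the question is settled inside a removed region of bounded size which does not contain $v$. There are four cases.

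\begin{itemize}
\item If $v$ is cut off on the side of $D$, no simple crossing enters the polygon containing it. So $\varphi^+=0$.
\item If $v$ is cut off on the side of $A$, a crossing separating it from $D$ must enter the remaining polygon through the exposed side of the triangle. By Lemma \ref{single}(a), $\varphi^+$ has small mean.
\item If the third vertex belongs to $C$ and $v$ is on the side of $A$, Lemma \ref{single}(b) provides a crossing inside the removed region. It has $v$ on the side of the corner, so $\varphi^+$ has mean close to $1$.
\item If the third vertex belongs to $C$ and $v$ is on the side of $D$, a separating crossing must enter the polygon containing $v$ through a single edge. As in Lemma \ref{single}(a), all open paths from that edge stay in the removed region. They do not separate $v$ from $D$, so $\varphi^+$ has small mean.
\end{itemize}

We conclude that $n^{-2}\,\E\sum_vg(M_n,v)^2\to0$. Both functions $\Theta$ increase with $A$, and adding an arc $I$ to $A$ increases $\Theta^{\site}(v)$ by at most $X^{\site}(I,C)$. The average over $\W$ is then removed as in the proof of Theorem \ref{main}. This proves the first assertion.

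For site percolation, the sum of the three coordinates tends to $1$ uniformly in $v$, and the image of the rescaled counting measure converges to the LQG area measure (Theorem 1.3 in \cite{HS} and the discussion following it). By the first assertion, the two embeddings are close outside a set of $o(n^2)$ vertices. The second assertion follows. \qed

\subsection{Proof of Theorem \ref{half}}

On the UIHPT, the steps of Algorithm \ref{alg1} are i.i.d.\ with law $\mu$, and the polygons cut off are Boltzmann given their perimeters \cite{A05}. Fix a large $K$. Run the algorithm, with an independent colouring, from the boundary point $-K\lambda$. Let $Q$ be the polygon cut off when the origin is swallowed.

The boundary of $Q$ consists of a segment $[-x,y]$ of the original boundary and of a complementary arc $J$. By the invariance principle, $(x,y,|J|)/(K\lambda)$ converges in law as $\lambda\to\infty$. The limit is a triple of positive random variables whose law does not depend on $K$. For large $K$, with high probability $Q$ contains $A=[-\lambda a,0]$ and the point $\lambda a'$.

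Let $C=[\lambda a',y]$. A crossing in the half-plane either stays in $Q$ or leaves it through $J$. So for every model, writing $X_Q$ for crossing probabilities in $Q$,
$$X^*_Q(A,C)\le X^*_\lambda\le X^*_Q(A,C\cup J).$$
For fixed $K$, all the arcs involved are comparable to the perimeter of $Q$. By Theorem \ref{main}, both bounds differ from their site analogues by a quantity tending to $0$ in probability. The two site bounds differ by at most $X^{\site}_Q(A,J)$. By Lemma \ref{rare}(a), this tends to $0$ in probability when $\lambda\to\infty$ and then $K\to\infty$. \qed

\begin{thebibliography}{99}\small
\bibitem{AGMT} D. Ahlberg, S. Griffiths, R. Morris and V. Tassion. Quenched Voronoi percolation. \emph{Adv. Math.} 286, 2016.
\bibitem{A05} O. Angel. Scaling of percolation on infinite planar maps, I. arXiv:math/0501006.
\bibitem{AC} O. Angel and N. Curien. Percolations on random maps I: half-plane models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51, 2015.
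\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES} 90, 1999.
\bibitem{Be} J. Bertoin. \emph{L\'evy processes}. Cambridge University Press, 1996.
\bibitem{CN} F. Camia and C. M. Newman. Two-dimensional critical percolation: the full scaling limit. \emph{Comm. Math. Phys.} 268, 2006.
\bibitem{Ca} J. L. Cardy. Critical percolation in finite geometries. \emph{J. Phys. A} 25, 1992.
\bibitem{CLG} N. Curien and J.-F. Le Gall. Scaling limits for the peeling process on random maps. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53, 2017.
\bibitem{GM} E. Gwynne and J. Miller. Convergence of percolation on uniform quadrangulations with boundary to $\mathrm{SLE}_6$ on $\sqrt{8/3}$-Liouville quantum gravity. \emph{Ast\'erisque} 429, 2021.
\bibitem{HS} N. Holden and X. Sun. Convergence of uniform triangulations under the Cardy embedding. \emph{Acta Math.} 230, 2023. arXiv:1905.13207.
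\bibitem{Ko} B. Kolev. Sous-groupes compacts d'hom\'eomorphismes de la sph\`ere. \emph{Enseign. Math.} 52, 2006.
\bibitem{MR} M. Mourichoux and A. Riera. Scaling limits for peeling explorations of the Brownian half-plane. arXiv:2610.28445.
\bibitem{O1} OpenAI. Cardy's formula for critical Poisson--Voronoi percolation. Preprint, github.com/openai/math, 2026.
\bibitem{O2} OpenAI. Canonical conformal limits of subcritical FK planar maps. Preprint, github.com/openai/math, 2026.
\bibitem{Ri} L. Richier. Universal aspects of critical percolation on random half-planar maps. \emph{Electron. J. Probab.} 20, 2015.
\bibitem{SS} O. Schramm and J. E. Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.} 171, 2010.
\bibitem{Sm} S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. \emph{C. R. Acad. Sci. Paris} 333, 2001.
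\end{thebibliography}

\end{document}
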